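\documentclass[a4paper,10pt,DIV=13]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,lmodern,enumitem,hyperref}
\setlist{nosep,leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\PL}{\mathbf{PL}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
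\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Hyperuniform processes as short-range perturbations of a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Ginibre ensemble and the zeros of the Gaussian entire function are perturbed lattices whose perturbations become independent exponentially fast with the distance. For the zeros, near independence was conjectured by Sodin and Tsirelson. For the Ginibre ensemble, the matching is obtained by adding an independent Gaussian free field to the argument of the characteristic polynomial. In every dimension, we prove that a point process which is a local function of i.i.d.\ variables is hyperuniform if and only if it is a short-range perturbation of a lattice.
\end{abstract}

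\section{Introduction}
\subsection{Setting and main results}
Fix $d\ge1$ and a lattice $\La\subset\R^d$ of covolume $1$, with fundamental parallelotope $\DD$. A \emph{perturbation field} is a family $p=(p_x)_{x\in\La}$ of random vectors whose law is invariant under the shifts of $\La$. Together with an independent variable $U$, uniform in $\DD$, it defines the stationary point process
\[
\PL:=\{x+U+p_x,\ x\in\La\}.
\]
A stationary point process is \emph{hyperuniform} if the variance of its number of points in the ball $\B_r$ is $o(r^d)$. It is \emph{of class I} if this variance is $O(r^{d-1})$.

A lattice with independent perturbations is the standard picture of a hyperuniform process \cite{GS}. How far is this picture true in general? The question has mostly been studied through the \emph{size} of the perturbations. Dereudre, Flimmel, Huesmann and Lebl\'e \cite{DFHL} proved that a finite $d$-th moment implies hyperuniformity when $d\le2$, and that no bound on the size does when $d\ge3$. Conversely, most hyperuniform planar processes are perturbed lattices with a finite second moment \cite{LRY,BDG,HL}. These converse results give no control on the \emph{dependence} between the perturbations, which is the subject of this paper.

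Call a function of $r\ge1$ \emph{negligible} if it is at most $C\exp(-r^\gamma)$ for some $C,\gamma>0$.

\begin{definition}\label{def:SR}
A perturbation field $p$ \emph{decouples at rate $\epsilon(r)$} if there is $K>1$ with the following property. For every $r\ge1$, one can couple $p$ with two mutually independent copies $p',p''$ of $p$ so that, with probability at least $1-\epsilon(r)$,
\[
|p_x-p'_x|\le\epsilon(r)\ \text{ for all }|x|\le r,\qquad |p_x-p''_x|\le\epsilon(r)\ \text{ for all }|x|\ge Kr.
\]
It decouples \emph{exactly} if these differences can be taken to be $0$. It is \emph{short-range} if it decouples at a negligible rate and $\P[|p_0|>r]$ is negligible.
\end{definition}

Our main result concerns the two basic disordered hyperuniform processes of the plane.

\begin{theorem}[Ginibre ensemble and Gaussian zeros]\label{theo:main}
Let $\X$ be the infinite Ginibre ensemble or the zero set of the Gaussian entire function, normalized to have intensity $1$. For every planar lattice $\La$ of covolume $1$, there are a perturbation field $p$ and constants $C,c>0$ such that:
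\begin{itemize}
\item $\{x+p_x,\ x\in\La\}$ has the law of $\X$, and hence so does $\PL$.
\item $\P[|p_0|>r]\le C e^{-cr^3}$.
\item $p$ decouples at rate $Ce^{-cr}$.
\end{itemize}
For the Ginibre ensemble the decoupling is exact. Thus $(p_x)_{|x|\le r}$ and $(p_x)_{|x|\ge Kr}$ are independent up to an error $Ce^{-cr}$ in total variation.
\end{theorem}

For the zeros, Sodin and Tsirelson \cite{ST} proved the first item with a Gaussian tail. They conjectured that the perturbations can be chosen ``nearly independent on large distances'' (see also \cite[Sec.~4]{Sodin}). Theorem \ref{theo:main} proves this, and their tail bound is retained.

Our second result holds in every dimension. Let $Q_x:=x+\DD$ be the \emph{cells} of $\La$, and let $N_x$ be the number of points of a process $\X$ in $Q_x$. Two configurations are \emph{$\eta$-close in a cell} if some bijection between their points in that cell moves each point by at most $\eta$. Let $\xi=(\xi_x)_{x\in\La}$ be i.i.d., with any state space, and let $\xi^r$ be obtained from $\xi$ by resampling the variables outside $\B_r$. A point process $\X=\X(\xi)$ is \emph{local} if:
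\begin{itemize}
\item the map $\xi\mapsto\X(\xi)$ commutes with the shifts of $\La$, and $\P[N_0>r]$ is negligible;
\item for some negligible $\epsilon$, the configurations $\X(\xi)$ and $\X(\xi^r)$ are $\epsilon(r)$-close in $Q_0$ with probability at least $1-\epsilon(r)$.
\end{itemize}
This class contains non-hyperuniform processes, such as the Poisson process, and hyperuniform ones, such as the Gaussian zeros (see Section \ref{sec:GEF}).

\begin{theorem}[Characterization of hyperuniformity]\label{theo:local}
Let $d\ge1$ and let $\X$ be a local process with $\E[N_0]=1$. The following are equivalent:
\begin{enumerate}
\item $\X+U$ is hyperuniform.
\item $\X+U$ is hyperuniform of class I.
\item $\X$ has the law of $\{x+p_x,\ x\in\La\}$ for a short-range perturbation field $p$.
\end{enumerate}
\end{theorem}

Within this class, the range of the perturbations therefore detects hyperuniformity in all dimensions, including those in which their size does not.

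\subsection{About the construction}
All our matchings come from an integer flow on $\La$ with divergence $N_x-1$. The difficulty is to find a flow that is both integer-valued and weakly dependent. In the plane we use the winding numbers of a random phase which has a vortex at each point of $\X$.

For the Gaussian zeros, this phase is the argument of the function. For the Ginibre ensemble, the natural candidate is the argument of the characteristic polynomial. Its gradient is the rotated electric field, whose correlations decay only like $|x|^{-2}$. We add an \emph{independent} Gaussian free field to the phase. This does not move the vortices, and for one value of its variance the slow correlations cancel. The main point of the proof is that they cancel for all observables at once. Up to a very small error, the interior of a disc and the exterior of a larger one interact through a single Szeg\H{o}-type factor (Proposition \ref{prop:factor}), and the free field contributes the inverse of that factor.

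\subsection{Connection with the literature}
\subsubsection*{From mixing to hyperuniformity}
That mixing perturbations preserve hyperuniformity is proved in \cite{KLLY,Fli}, and \cite{LK} studies the persistence of variance under general transports. The implication $3\Rightarrow2$ of Theorem \ref{theo:local} is of this type, and we prove it only for completeness. To our knowledge, the converse and Theorem \ref{theo:main} are new. The gravitational allocation of \cite{NSV} is an explicit transport to the Gaussian zeros, but it starts from Lebesgue measure and does not provide a matching with a lattice.

\subsubsection*{Borrowed ideas}
Passing from integer flows to matchings is standard, see e.g.\ \cite{MU}. That a free divergence-free component makes electrostatics local was observed by Maggs and Rossetto \cite{MR}. The free field appears in the Ginibre ensemble in \cite{RV}, and regularized Coulomb sums are studied in \cite{SWY}. Our change of basis in Section \ref{sec:factor} is modelled on the Wiener--Hopf proofs of Szeg\H{o}'s theorem, see e.g.\ \cite{BW}. The almost independence of the Gaussian entire function is developed in \cite{NS}. Proposition \ref{prop:poincare} is an integer-valued, probabilistic relative of the exactness results for local observables in \cite{KS}.

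\subsection{Open questions}
\subsubsection*{Other processes}
We use the determinantal structure of the Ginibre ensemble, and we do not treat the Coulomb gas at other temperatures. We also do not know whether Theorem \ref{theo:local} extends to all rapidly mixing processes. The tail in Theorem \ref{theo:main} is presumably not optimal, since hole probabilities are of order $e^{-cr^4}$.

\subsubsection*{Why covariances are not enough}
It is asked in \cite{DFHL} whether, for $d=2$, a finite second moment and summable covariances of the $p_x$ imply class I. They do not, which is one reason for Definition \ref{def:SR}. Tile the plane by $n\times n$ squares with corners in $\Z^2$, with a uniformly random offset. Send each lattice point, independently, to a corner of its square, using bilinear weights. Given the tiling the $p_x$ are independent and centered, so they are uncorrelated. A corner receives $n^2$ points on average, so for $n\ge4r$ the number variance in $\B_r$ is at least $\pi r^2n^2-\pi^2r^4\ge r^2n^2$. Choosing $n$ at random with weights proportional to $n^{-7/2}$ gives uncorrelated square-integrable perturbations with number variance at least $cr^{3/2}$.

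\subsection{Plan of the paper}
Section \ref{sec:prelim} sets up flows and recalls facts about the Ginibre ensemble. Section \ref{sec:routing} turns flows into matchings. Theorem \ref{theo:main} is proved in Section \ref{sec:ginibre} for the Ginibre ensemble and in Section \ref{sec:GEF} for the zeros. Theorem \ref{theo:local} is proved in Section \ref{sec:local}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Some notation}
The constants $C,c>0$ depend only on $\La$ and on the law of the process, and may change from line to line. We write $\X(g):=\sum_{z\in\X}g(z)$. Two lattice points are \emph{neighbors} if they differ by a basis vector. We let $\|x\|$ be the supremum norm of the coordinates of $x$ in the basis of $\La$, and $\Lambda(x,L):=\{y\in\La,\ \|y-x\|\le L\}$.

\subsection{Flows}\label{sec:flows}
A \emph{flow} for $\X$ is an antisymmetric integer-valued function $J$ on pairs of neighbors such that
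\[
\sum_yJ(y,x)=N_x-1\qquad\text{for all }x\in\La.
\]
The \emph{load} of the cell $x$ is $T_x:=1+\sum_yJ(y,x)^+=N_x+\sum_yJ(x,y)^+$. We always assume that the law of $(\X,J)$ is $\La$-invariant and that $\E[N_0]=1$.

Decoupling of $(\X,J)$ is defined as in Definition \ref{def:SR}. The condition on $|p_x-p'_x|$ is replaced by: the two flows agree across the faces of $Q_x$, and the two configurations are $\epsilon(r)$-close in $Q_x$ (equal, for exact decoupling). The same change is made for $p''$. We will also use the condition
\begin{equation}\label{EM}
\text{for some }a>0,\qquad \E\exp\Big(a\sum_{x\in S}T_x\Big)\le C^{|S|}\quad\text{for all finite }S\subset\La.
\end{equation}

\subsubsection*{Planar flows from phases}
Let $d=2$. Suppose that $W$ is a real antisymmetric function on the oriented sides $e=(v,v')$ of the cells, and that $u:\La\to[0,2\pi)$ satisfies
\begin{equation}\label{phase}
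\sum_{e\in\partial Q_x}W_e=2\pi(N_x-1),\qquad u_{v'}-u_v\equiv W_e\pmod{2\pi},
\end{equation}
with $\partial Q_x$ oriented counterclockwise. Then
\begin{equation}\label{defJ}
J_e:=\frac1{2\pi}\big(W_e-u_{v'}+u_v\big)
\end{equation}
is an integer, and sending $J_e$ units across $e$ from its right to its left defines a flow. Since $|J_e|\le1+|W_e|$, condition \eqref{EM} holds as soon as, for some $a>0$ and all finite sets $S$ of sides,
\begin{equation}\label{EMW}
\E\exp\Big(a\sum_{e\in S}|W_e|\Big)\le C^{|S|}.
\end{equation}

\subsection{Generalities on the Ginibre ensemble}
Let $d\mu=e^{-\pi|z|^2}dz$ on $\C$, and $e_k(z):=\sqrt{\pi^k/k!}\,z^k$. Let $P_N$ be the orthogonal projection of $L^2(\mu)$ onto the span of $e_0,\dots,e_{N-1}$, and let $\X_N$ be the associated determinantal process. The infinite Ginibre ensemble $\X=\X_\infty$ corresponds to $P=P_\infty$. We use the following standard facts \cite{HKPV}.
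\begin{itemize}
\item For $N<\infty$ and bounded $\sigma$, we have $\E\prod_{z\in\X_N}\sigma(z)=\det\big(\int\bar e_j\,\sigma\,e_k\,d\mu\big)_{0\le j,k<N}$.
\item $\Var\,\X_N(g)=\|(1-P_N)gP_N\|_{\mathrm{HS}}^2\le\int|g|^2$, and $\E\,e^{t|\X\cap A|}\le e^{(e^t-1)|A|}$.
\item Bounded, compactly supported linear statistics of $\X_N$ converge jointly in law to those of $\X$.
\end{itemize}
Berman \cite[Thm.~1.1]{Berman} proved that, for the $N$-point spherical ensemble, the centered linear statistic of a real smooth $g$ has exponential moment at most $\exp\big(\frac{N}{N+1}\frac1{8\pi}\int|\nabla g|^2\big)$. The Dirichlet integral is conformally invariant, and $\X$ is the local limit of the spherical ensemble. By Fatou's lemma,
\begin{equation}\label{berman}
\E\exp\Big(\X(g)-\int g\Big)\le\exp\Big(\frac1{8\pi}\int|\nabla g|^2\Big)\qquad\text{for real }g\in C_c^\infty(\C).
\end{equation}

Fix a smooth radial function $\chi$, equal to $1$ on $\B_1$ and to $0$ outside $\B_2$, and let $\chi_R:=\chi(\cdot/R)$.

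\begin{lemma}\label{lem:sums}
Let $g$ be bounded and equal, outside some disc, to $H$ or to $\Im H$, where $H$ is holomorphic near infinity and $H(\infty)=0$. Then $\X_N(\chi_Rg)$ converges in $L^2$ as $R\to\infty$, uniformly in $N\le\infty$. We denote the limit by $\X_N(g)$. The limit of $\X(\chi_Rg)-\int\chi_Rg$ is unchanged if the cutoff is centered at another point.
\end{lemma}
\begin{proof}
H\"ormander's inequality in $L^2(\mu)$ reads $\|(1-P)F\|^2\le\pi^{-1}\|\bar\partial F\|^2$. For $G\in C_c^\infty$ it gives
\begin{equation}\label{horm}
\Var\,\X(G)=\|(1-P)GP\|_{\mathrm{HS}}^2\le\frac1\pi\int|\bar\partial G|^2.
\end{equation}
Take $G=(\chi_{R'}-\chi_R)H$ with $R'\ge R$ large. By rotation invariance $\X_N(G)$ is centered, and $PG$ lowers the degree of polynomials. Hence $(1-P_N)GP_N=(1-P)GP_N$, and $\E|\X_N(G)|^2\le CR^{-2}$ for all $N$. The last assertion follows from \eqref{horm} applied to $(\chi_R(\cdot-x)-\chi_R)H$.
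\end{proof}

\section{From flows to matchings}\label{sec:routing}
\begin{proposition}\label{prop:routing}
Let $J$ be a flow for $\X$. In each of the following cases there is a perturbation field $p$, on an extended probability space, with $\{x+p_x\}=\X$ and the stated properties.
\begin{enumerate}
\item If $\P[T_0>r]$ is negligible and $(\X,J)$ decouples at a negligible rate, then $p$ is short-range.
\item If \eqref{EM} holds and $(\X,J)$ decouples at rate $Ce^{-cr}$, then $\P[|p_0|>r]\le Ce^{-cr^{d+1}}$ and $p$ decouples at rate $Ce^{-cr}$. It decouples exactly if $(\X,J)$ does.
\end{enumerate}
\end{proposition}

\subsection{Following the arrows}
Draw $J(x,y)^+$ arrows from $x$ to $y$. The \emph{entries} of a cell are its lattice point and its incoming arrows. Its \emph{exits} are its particles, i.e.\ its points of $\X$, and its outgoing arrows. There are $T_x$ of each. Pair them by a uniform bijection, independently in each cell.

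Start from a particle and follow the pairings backwards. No arrow is used twice. At its first visit to a cell $y$, the path ends at the lattice point $y$ with probability $1/T_y$. Let $A(x,n)$ be the event that the path of some particle of $Q_x$ visits more than $n$ cells. Given $(\X,J)$, this event depends only on the pairings in $\Lambda(x,n)$, and
\begin{equation}\label{survive}
\P[A(x,n)\mid\X,J]\le T_x\max_S\prod_{y\in S}\Big(1-\frac1{T_y}\Big)\le T_x\max_S\exp\Big(-\frac{n^2}{\sum_{y\in S}T_y}\Big).
\end{equation}
The maximum is over the connected sets $S\ni x$ of size $n$, of which there are at most $C^n$.

In case 1, all loads in $\Lambda(x,n)$ are at most $\sqrt n$ outside an event of negligible probability. Hence $\P[A(x,n)]$ is negligible. In case 2, for any $M$, \eqref{survive} gives
\[
\P[A(x,n)\mid\X,J]\le Mn\,e^{-n/M}+\sum_S\exp\Big(a\sum_{y\in S}T_y-aMn\Big).
\]
Multiply these bounds, expand the product, and apply \eqref{EM} with $M$ large. We obtain
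\begin{equation}\label{joint}
\P\Big[\bigcap_iA(x_i,n_i)\Big]\le\prod_iCe^{-cn_i}\qquad\text{when the cubes }\Lambda(x_i,n_i)\text{ are disjoint.}
\end{equation}

In both cases, every particle is joined to a lattice point, and different particles to different points. By invariance, the probability that $0$ is reached equals $\E[N_0]=1$. We thus get an invariant bijection $x\mapsto z(x)$ from $\La$ to $\X$. The path from $0$ leaves $\Lambda(0,s)$ with probability at most $\sum_y\P[A(y,\max(s,\|y\|))]$, which is negligible. In case 1 we set $p_x:=z(x)-x$.

\subsection{Shortening the long paths}
In case 2 we improve the tail by cutting long paths into pieces. Erase the loops from each path, and orient it from its lattice point to its particle. A cell $y$ lies on at most $T_y$ paths.

\paragraph{A local scale.}
Let $L_0\ge100$ be a large constant. For an integer $L\ge L_0$, call $\Lambda(y,L)$ \emph{crowded} if its total load exceeds $6^{-d-2}L^{d+1}$. Define
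\[
\rho(x):=\max\Big(L_0,\ \sup_{\Lambda(y,L)\text{ crowded}}\big(L-\tfrac1{100}\|x-y\|\big)\Big).
\]
By \eqref{EM}, a given cube of radius $L$ is crowded with probability at most $Ce^{-cL^{d+1}}$. Therefore
\begin{equation}\label{rhotail}
\P[\rho(0)>r]\le Ce^{-cr^{d+1}}.
\end{equation}
The function $\rho$ is $\frac1{100}$-Lipschitz, and $\Lambda(x,L)$ is not crowded when $L>\rho(x)$.

On a path $(y_0,\dots,y_n)$, set $t_0=0$ and $t_{i+1}=t_i+\lceil\rho(y_{t_i})\rceil$ as long as this is at most $n$. The cells $y_{t_i}$, $i\ge1$, are the \emph{checkpoints} of the path. A path is \emph{long} if it has a checkpoint, in which case $n\ge L_0$. The \emph{zone} of a long path is $\Lambda(y_n,3n)$. It contains $\Lambda(y,\rho(y))$ for each checkpoint $y$ of the path. A \emph{cluster} is a connected component of the intersection graph of the zones.

\begin{claim}\label{claim:cluster}
If $L_0$ is large enough, the probability that a cluster contains $0$ and leaves $\Lambda(0,s)$ is at most $Ce^{-cs}$.
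\end{claim}
\begin{proof}
Take a finite chain of zones leading from $0$ out of $\Lambda(0,s)$, and apply Vitali's covering lemma. We get disjoint zones $\Lambda(x_i,3n_i)$, $1\le i\le k$, whose triples form a chain starting at $0$, with $\sum n_i\ge s/18$. Given the $n_i$, there are at most $\prod Cn_i^{2d}$ choices of centers. By \eqref{joint}, the probability is at most
\[
e^{-cs/36}\sum_{k\ge1}\Big(\sum_{n\ge L_0}Cn^{2d}e^{-cn/2}\Big)^k,
\]
and the series converges for $L_0$ large.
\end{proof}

\paragraph{Helpers.}
In each cluster, treat the checkpoints in lexicographic order of the starting points of their paths, and then along each path. A checkpoint $y$ takes as its \emph{helper} the lexicographically first point of $\Lambda(y,\rho(y))$ whose own path is not long and which has not yet been taken.

Such a point exists. Write $\rho=\rho(y)$. Each checkpoint in $\Lambda(y,3\rho)$ is preceded on its path by its own segment, which has at least $\rho/2$ cells and lies in $\Lambda(y,5\rho)$. The cube $\Lambda(y,\lceil5\rho\rceil)$ is not crowded, so there are at most $2\cdot6^{-d-2}(6\rho)^{d+1}/\rho=\rho^d/3$ such checkpoints. An unavailable point of $\Lambda(y,\rho)$ is either the helper of one of them, or the start of a path whose first checkpoint is one of them. So at most $2\rho^d/3$ points are unavailable, out of at least $\rho^d$.

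For a long path starting at $x$, with helpers $h_1,\dots,h_k$, we change the partners to
\[
x\mapsto z(h_1),\qquad h_i\mapsto z(h_{i+1})\ \ (i<k),\qquad h_k\mapsto z(x).
\]
This gives a new invariant bijection $x\mapsto x+p_x$. Since $\rho$ is $\frac1{100}$-Lipschitz, $|p_x|\le C\rho(x)$ for every $x$. The tail bound follows from \eqref{rhotail}.

\subsection{Decoupling}
We first define events $G(x,s)$ with the following property. If two realizations both belong to $G(x,s)$ and have the same arrows and pairings in $\Lambda(x,s)$, then they match $x$ to corresponding particles.

In case 1, let $G(x,s)$ be the event that the path from $x$ stays in $\Lambda(x,s)$. Its complement has negligible probability. In case 2, require that:
\begin{itemize}
\item for all $y$, every path ending in $Q_y$ visits at most $(s+\|y-x\|)/100$ cells;
\item every crowded cube $\Lambda(y,L)$ has $L\le(s+\|y-x\|)/1000$;
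\item the cluster containing $x$, if there is one, lies in $\Lambda(x,s/10)$.
\end{itemize}
By the first condition, a path that starts in $\Lambda(x,s/5)$, or whose zone meets this cube, stays in $\Lambda(x,s/2)$. By the second, $\rho$ is determined on $\Lambda(x,s/2)$ by the loads in $\Lambda(x,s)$. So the two realizations have the same cluster at $x$, with the same helpers. By the estimates above, $\P[G(x,s)^c]\le Ce^{-cs}$.

Now couple $(\X,J)$ with two independent copies, at radius $Cr$, and draw independent pairings for the copies. In each inner cell where the data agree with the first copy, use the pairing of that copy, identifying close particles. Do the same in the outer cells with the second copy, and draw the remaining pairings afresh. The pairings of $(\X,J)$ then have the correct conditional law.

Apply $G(x,s)$ with $s=r$ for $|x|\le r$, and with $s=c|x|$ for $|x|\ge K'r$, where $K'$ is large. A union bound over $x$ shows that $p$ decouples at the stated rate. This proves Proposition \ref{prop:routing}. \qed

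\section{The Ginibre ensemble}\label{sec:ginibre}
\subsection{The flow}
For a side $e=(v,v')$, let
\[
\omega_e(z):=\operatorname{Arg}\frac{v'-z}{v-z}=\Im\int_e\frac{dw}{w-z},\qquad
\Phi_e:=\lim_{R\to\infty}\Big(\X(\chi_R\omega_e)-\int\chi_R\omega_e\Big).
\]
By Lemma \ref{lem:sums}, $\Phi_e$ is well defined and commutes with shifts. The sum of the $\omega_e$ around a cell is $2\pi$ times its indicator, so the sum of the $\Phi_e$ around $Q_x$ is $2\pi(N_x-1)$.

Let $\psi$ be a whole-plane Gaussian free field, defined up to a constant, independent of $\X$ and with covariance $-\frac12\log|z-z'|$. Fix a smooth radial probability density $\varphi$ supported in $\B_1$, and set
\[
\psi_v:=(\psi*\varphi)(v),\qquad W_e:=\Phi_e+\psi_{v'}-\psi_v.
\]
Let $u_0$ be uniform in $[0,2\pi)$ and independent of $(\X,\psi)$. It extends uniquely to a function $u$ satisfying \eqref{phase}. Given $W$, the function $u$ is uniform on the circle of solutions of \eqref{phase}, so the origin plays no special role. The flow $J$ defined by \eqref{defJ} is therefore jointly invariant with $\X$.

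\begin{lemma}
The bound \eqref{EMW} holds.
\end{lemma}
\begin{proof}
Summing over signs, it suffices to bound $\E\exp(\sum_{e\in S}a_eW_e)$ by $C^{|S|}$ for $a_e=\pm1$. Let $F$ be the convolution of $\varphi$ with the complex measure $\sum a_e\,dw|_e$. Then $\|F\|_2^2\le C|S|$.

The Gaussian part is $\psi$ tested against $-\operatorname{div}F$, so its variance is at most $C|S|$. Split $\sum a_e\omega_e=g+g_0$, where $g:=\sum a_e\,\omega_e*\varphi$. By harmonicity, $g_0$ is bounded by $C$ and supported in a set of area at most $C|S|$. Hence $\E e^{2\X(g_0)}\le C^{|S|}$. The function $g$ is the imaginary part of a Cauchy transform of $F$, so $\|\nabla g\|_2\le C\|F\|_2$ by Plancherel's theorem. We apply \eqref{berman} to $2\chi_Rg$, and conclude by Fatou's lemma and the Cauchy--Schwarz inequality.
\end{proof}

By Proposition \ref{prop:routing}, it remains to prove that $(\X,J)$ decouples exactly at an exponential rate.

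\subsection{A factorization identity}\label{sec:factor}
Let $\ell$ be a large integer, and set
\[
m:=\ell^2,\qquad r_1:=\ell/100,\qquad r_2:=100\,\ell.
\]
Let $\X^\inn$ be the configuration in $\{|z|\le r_1\}$. Let $\X^\out$ be the configuration in $\{|z|\ge r_2\}$, together with the number of points in $\{|z|<r_2\}$. For a function $s$ of modulus $1$, define the complex measure
\[
D[s]:=\E\Big[\prod_{z\in\X}s(z)\,;\ (\X^\inn,\X^\out)\in\cdot\,\Big],
\]
and let $D^\inn[s]$, $D^\out[s]$ be its marginals.

Let $H_-$ be holomorphic in $\{|z|>r_1\}$ with $H_-(\infty)=0$. Let $H_+$ be holomorphic in $\{|z|<r_2\}$ with $H_+(0)=0$, and let $q\in\Z$. Set
\[
s_-:=e^{i\Im H_-}\ \text{ on }|z|>r_1,\qquad s_+:=e^{i\Im H_+}\ \text{ and }\ s_0:=(z/|z|)^q\ \text{ on }|z|<r_2,
\]
each function being $1$ elsewhere. The infinite product of $s_-$ is defined by Lemma \ref{lem:sums}. Finally, let
\[
\I:=\frac1{2\pi i}\oint_{|z|=\ell}H_+(z)H_-'(z)\,dz.
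\]

\begin{proposition}\label{prop:factor}
If $|H_\pm|\le h:=m/10$ and $|q|\le m$, then
\[
\Big\|e^{\Re\I/2}\,D[s_-s_0s_+]-\one_{q=0}\,D^\inn[s_-]\otimes D^\out[s_+]\Big\|_\TV\le Ce^{-m/2}.
\]
\end{proposition}

We need a stability estimate for determinants. The norm $\|F\|$ of a polynomial is the sum of the moduli of its coefficients.

\begin{lemma}\label{lem:stab}
Let $G_i=U_i^*V_i$ and $\Delta_i$ be finitely many $N\times N$ matrices, where $U_i,V_i$ map $\C^N$ to a Hilbert space. Assume that $\sum U_i^*U_i\le1$, that $\sum V_i^*V_i\le1$, and that the trace norms of the $\Delta_i$ sum to at most $\epsilon$. Then, as polynomials in the variables $w_i$,
\[
\Big\|\det\sum_iw_iG_i\Big\|\le1,\qquad\Big\|\det\sum_iw_i(G_i+\Delta_i)-\det\sum_iw_iG_i\Big\|\le e^\epsilon-1.
\]
\end{lemma}
\begin{proof}
Write $\Delta_i=\tilde U_i^*\tilde V_i$, where both squared Hilbert--Schmidt norms equal the trace norm of $\Delta_i$. The map $(U_i,\tilde U_i)_i$ takes values in an orthogonal sum of spaces, two for each $i$. The $N$-th exterior power of this sum splits orthogonally according to the numbers $\mathbf n$ of factors in each space. Let $\mathcal U_{\mathbf n}$ be the components of the wedge of the images of the basis vectors, and define $\mathcal V_{\mathbf n}$ in the same way.

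By the Cauchy--Binet formula, $\det\sum w_i(G_i+\Delta_i)$ is a sum over $\mathbf n$ of monomials with coefficients $\langle\mathcal U_{\mathbf n},\mathcal V_{\mathbf n}\rangle$. The terms with no factor in a tilde space add up to $\det\sum w_iG_i$. Put $Z=\sum U_i^*U_i$ and $\tilde Z=\sum\tilde U_i^*\tilde U_i$. Over these terms, $\sum\|\mathcal U_{\mathbf n}\|^2=\det Z\le1$. Over the others,
\[
\sum\|\mathcal U_{\mathbf n}\|^2=\det(Z+\tilde Z)-\det Z\le\det(1+\tilde Z)-1\le e^\epsilon-1.
\]
For the first inequality, expand in an eigenbasis of $\tilde Z$ and use that the principal minors of $Z$ are at most $1$. The same bounds hold for $\mathcal V$, and we conclude by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
Let $E_0=\{r_1<|z|<r_2\}$. Partition $\{|z|\le r_1\}$ and $\{|z|\ge r_2\}$ into finitely many \emph{inner} and \emph{outer} Borel sets $E_i$. It is enough to prove the bound for $\X_N$, uniformly in $N\ge4m$ and in the partition, with the measures restricted to the counts in the $E_i$. Indeed, the total variation norm is a supremum over finitely many counts in bounded sets, and these restrictions converge as $N\to\infty$ by Lemma \ref{lem:sums}.

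Put $s=s_-s_0s_+$. The restriction of $D[s]$ is then given by the coefficients of
\[
F(w):=\det\Big(\sum_iw_i\int_{E_i}\bar e_j\,s\,e_k\,d\mu\Big)_{0\le j,k<N},\qquad w_0=1.
\]

\paragraph{A change of basis.}
Let $a_\pm$ and $b_\pm$ be the Taylor polynomials of degree $m$, in the variable $z^{\pm1}$, of $e^{-H_\pm/2}$ and $e^{H_\pm/2}$ respectively. Cauchy's estimates give
\begin{equation}\label{taylor}
\begin{aligned}
|a_+-e^{-H_+/2}|&\le e^{h/2}2^{-m}&&\text{for }|z|\le r_2/2,&\quad |a_+|&\le2e^{h/2}\max(1,2|z|/r_2)^m,\\
|a_--e^{-H_-/2}|&\le e^{h/2}(r_1/|z|)^m&&\text{for }|z|\ge2r_1,&\quad |a_-|&\le2e^{h/2}\max(1,2r_1/|z|)^m,
\end{aligned}
\end{equation}
and likewise for $b_\pm$. Let $n:=2m$ and $n':=2m+q\in[m,3m]$. A column $k$ has type $+$ if $k<n$, and type $-$ otherwise. A row $j$ has type $+$ if $j<n'$, and type $-$ otherwise. Define
\[
\mathsf Ae_k:=a_\pm e_k,\qquad\mathsf Be_j:=b_\pm e_j,
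\]
according to the type of $k$ and of $j$. Both maps preserve the polynomials of degree less than $N$. Hence
\begin{equation}\label{changed}
\overline{\det\mathsf B}\,\det\mathsf A\;F(w)=\det\Big(\sum_iw_i\int_{E_i}\bar e_j\,\sigma_{\iota\iota'}\,e_k\,d\mu\Big),\qquad\sigma_{\iota\iota'}:=\bar b_\iota\,a_{\iota'}\,s,
\end{equation}
where $\iota$ is the type of $j$ and $\iota'$ is the type of $k$.

\paragraph{The determinant of the change of basis.}
The images under $\mathsf A$ of the columns of type $-$ span the multiples of the monic polynomial $z^na_-$. So $\det\mathsf A$ is the determinant of multiplication by $a_+$ on $\C[z]/(z^na_-)$. This equals $\prod_\zeta a_+(\zeta)$, where $\zeta$ runs over the roots of $z^na_-$.

By \eqref{taylor}, $\log a_\pm=-H_\pm/2+O(e^h2^{-m})$ on $\{|z|\le r_2/2\}$ and on $\{|z|\ge2r_1\}$ respectively. In particular, all the roots lie in $\{|z|<2r_1\}$. By the residue theorem, and since $\log a_+(0)=0$,
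\[
\sum_\zeta\log a_+(\zeta)=\frac1{2\pi i}\oint_{|z|=\ell}\log a_+\,(\log a_-)'\,dz=\frac\I4+O(me^h2^{-m}).
\]
The same holds for $\mathsf B$. As $me^h2^{-m}\le Ce^{-m/2}$, we obtain
\begin{equation}\label{szego}
\overline{\det\mathsf B}\,\det\mathsf A=e^{\Re\I/2}\big(1+O(e^{-m/2})\big).
\end{equation}

\paragraph{The new matrix is almost block diagonal.}
Let $\mathcal A:=\{2r_1\le|z|\le r_2/2\}\subset E_0$. We compare the symbols $\sigma$ with
\begin{align*}
\sigma'_{++}&:=s_-s_0\,\one_{|z|\le r_2/2},&\sigma'_{+-}&:=s_0\,e^{H_+/2}\,\overline{e^{-H_-/2}}\,\one_{\mathcal A},\\
\sigma'_{--}&:=s_0s_+\,\one_{|z|\ge2r_1},&\sigma'_{-+}&:=s_0\,e^{H_-/2}\,\overline{e^{-H_+/2}}\,\one_{\mathcal A}.
\end{align*}
On its support, each $\sigma'$ is what $\sigma$ becomes when the Taylor polynomials are replaced by the exponentials. If $j<n'$ and $k\ge n$, all angular frequencies of $\bar e_j\sigma'_{+-}e_k$ are at least $k-j+q\ge1$. If $j\ge n'$ and $k<n$, all those of $\bar e_j\sigma'_{-+}e_k$ are at most $-1$. So the matrices $G_i$ built from $\sigma'$ as in \eqref{changed} are block diagonal. Since $|\sigma'_{++}|,|\sigma'_{--}|\le1$, they satisfy the assumptions of Lemma \ref{lem:stab}, with one copy of $L^2(E_i,\mu)$ for each block.

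Let $\Delta_i$ be the matrices built from $\sigma-\sigma'$. Each point $z$ contributes a matrix of rank one to each block. The sum of the trace norms of the $\Delta_i$ is thus at most
\begin{equation}\label{trace}
\sum_{\iota,\iota'}\int|\sigma_{\iota\iota'}-\sigma'_{\iota\iota'}|\,\sqrt{k_\iota k_{\iota'}}\,dz,\qquad
k_+:=e^{-\pi|z|^2}\sum_{k<3m}|e_k|^2,\quad k_-:=e^{-\pi|z|^2}\sum_{k\ge m}|e_k|^2.
\end{equation}
The functions $k_\pm$ are Poisson probabilities. They satisfy $k_\pm\le1$, $k_+\le2^{3m}e^{-\pi|z|^2/2}$ and $k_-\le(e\pi|z|^2/m)^m$. Define
\[
\Gamma_+:=\max(1,2|z|/r_2)^m\sqrt{k_+},\qquad\Gamma_-:=\max(1,2r_1/|z|)^m\sqrt{k_-}.
\]
Our choice of $r_1$ and $r_2$ gives
\[
\Gamma_+\le2^{-m}e^{-|z|^2/2}\ \text{ for }|z|\ge r_2/2,\qquad\Gamma_-\le2^{-m}\ \text{ for }|z|\le2r_1,
\]
and $\Gamma_\pm\le1$ everywhere. Off the support of $\sigma'_{\iota\iota'}$, the integrand in \eqref{trace} is at most $4e^h\Gamma_\iota\Gamma_{\iota'}$, and one of the two small bounds applies. On the support, we use \eqref{taylor}. For the block $(-,-)$, the integrand is at most $3e^h(r_1/|z|)^m$. For the other blocks it is at most $3e^h2^{-m}$, on a set of area $O(m)$. Altogether, \eqref{trace} is at most $Cme^h2^{-m}\le Ce^{-m/2}$.

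\paragraph{Conclusion.}
Lemma \ref{lem:stab}, together with \eqref{changed} and \eqref{szego}, gives
\begin{equation}\label{almost}
\Big\|e^{\Re\I/2}F-\det\sum_iw_iG_i\Big\|\le Ce^{-m/2}.
\end{equation}
If $q\ne0$, the diagonal blocks are not square. The last determinant then vanishes, and we are done.

If $q=0$, that determinant is a product $F^\inn F^\out$ of two polynomials of norm at most $1$. The first involves only $H_-$ and the inner variables, and the second only $H_+$ and the outer variables. Let $\kappa^\inn$ and $\kappa^\out$ be their values when $H_\pm=0$ and all $w_i=1$. Apply \eqref{almost} with $H_+=0$, with $H_-=0$, and with both equal to $0$. Up to errors $Ce^{-m/2}$, we get
\[
D^\inn[s_-]=\kappa^\out F^\inn,\qquad D^\out[s_+]=\kappa^\inn F^\out,\qquad\kappa^\inn\kappa^\out=1.
\]
So $F^\inn F^\out$ is within $Ce^{-m/2}$ of $D^\inn[s_-]\otimes D^\out[s_+]$.
\end{proof}

\subsection{Decoupling of the flow}
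\subsubsection*{Decomposing the free field}
Let $r_0:=r_1/2$, $r_3:=2r_2$ and $\lambda:=r_0/r_3=1/40000$. Normalize $\psi$ to have mean zero on the circle of radius $r_0$. The Markov property of the free field gives
\begin{align*}
\psi_v&=\psi^\inn_v+\Im\sum_{k\ge1}\frac{\zeta_k}{\sqrt k}\Big(\frac v{r_0}\Big)^k&&\text{for }|v|\le r_0/2,\\
\psi_v&=\psi^\out_v+\zeta_0+\Im\sum_{k\ge1}\frac{\zeta'_k}{\sqrt k}\Big(\frac{r_3}v\Big)^k&&\text{for }|v|\ge2r_3.
\end{align*}
Here $\psi^\inn$ and $\psi^\out$ are mollified Dirichlet free fields in $\B_{r_0}$ and outside $\B_{r_3}$. The real Gaussian variable $\zeta_0$ has variance $V=\frac12\log(1/\lambda)\ge1$. The variables $\zeta_k,\zeta'_k$ are jointly Gaussian, each is standard complex, and
\begin{equation}\label{cross}
\E[\zeta_k\bar\zeta'_k]=0,\qquad\E[\zeta_k\zeta'_k]=-\lambda^k.
\end{equation}
The objects $\psi^\inn$, $\psi^\out$, $\zeta_0$ and the pairs $(\zeta_k,\zeta'_k)$ are independent. All this can be checked on covariances. For instance, \eqref{cross} reproduces the covariance $-\frac12\log|1-v/v'|$ between an inner vertex $v$ and an outer vertex $v'$.

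For $k\ge1$, define
\[
Y_k:=\X\big((r_0/z)^k\one_{|z|>r_1}\big),\qquad Y'_k:=\X\big((z/r_3)^k\one_{|z|<r_2}\big).
\]
These variables are centered, and
\begin{equation}\label{Yk}
\E|Y_k|^2+\E|Y'_k|^2\le C\ell^24^{-k}.
\end{equation}
This follows from $\Var\,\X(g)\le\int|g|^2$, except for the part of $Y_1$ beyond a smooth cutoff at radius $2r_1$, for which we use \eqref{horm}. Set
\[
\alpha_k:=\zeta_k-\frac{Y_k}{\sqrt k},\qquad\beta_k:=\zeta'_k-\frac{Y'_k}{\sqrt k},
\]
and define two angles in $\R/2\pi\Z$:
\[
\alpha_0:=u_0-\psi^\inn_0,\qquad\beta_0:=\alpha_0+\zeta_0-\sum_{z\in\X,\,|z|<r_2}\arg z.
\]

\begin{claim}\label{claim:functions}
In the cells with $|x|\le c\ell$, the pair $(\X,J)$ is a function of $Z^\inn:=(\X^\inn,\psi^\inn,(\alpha_k)_{k\ge0})$. In the cells with $|x|\ge C\ell$, it is a function of $Z^\out:=(\X^\out,\psi^\out,(\beta_k)_{k\ge0})$.
\end{claim}
\begin{proof}
Let $e=(v,v')\subset\B_{r_0/2}$. For $|z|>r_1$ we have $\omega_e(z)=\Im[\log(1-v'/z)-\log(1-v/z)]$. Expanding the logarithms, we find
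\[
W_e=(\text{a function of }\X^\inn)+\psi^\inn_{v'}-\psi^\inn_v+\Im\sum_{k\ge1}\frac{\alpha_k}{\sqrt k}\,\frac{v'^k-v^k}{r_0^k}.
\]
Together with $u_0=\alpha_0+\psi_0^\inn$, this determines $u$ and $J$ near the origin.

Let $e$ lie outside $\B_{2r_3}$. For $|z|<r_2$ we have $\omega_e(z)=\omega_e(0)+\Im[\log(1-z/v')-\log(1-z/v)]$. The same computation shows that $W_e$ is a function of $Z^\out$.

Finally, let $|v|\ge2r_3$, and sum $W$ along a path from $0$ to $v$. Modulo $2\pi$, a point $z$ with $|z|<r_2$ contributes $\arg(-v)-\arg z+\Im\log(1-z/v)$. Therefore
\[
u_v\equiv\beta_0+\psi^\out_v+\Im\sum_{k\ge1}\frac{\beta_k}{\sqrt k}\Big(\frac{r_3}v\Big)^k+(\text{a function of }\X^\out).\qedhere
\]
\end{proof}

\begin{claim}\label{claim:TV}
The law of $(Z^\inn,Z^\out)$ is within $Ce^{-c\ell}$ of the product of its marginals, in total variation.
\end{claim}
\begin{proof}
It suffices to be within $Ce^{-c\ell}$ of some product measure. The fields $\psi^\inn$ and $\psi^\out$ are independent of each other and of the remaining variables, because $\alpha_0$ is uniform and independent of $(\X,\psi)$. So we may ignore them.

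\emph{High modes.} Given $\X$ and the modes $k\le\ell$, the pairs $(\alpha_k,\beta_k)$ with $k>\ell$ are independent Gaussian vectors. Their law is within $C\sum_{k>\ell}(|Y_k|+|Y'_k|+\lambda^k)$ of that of independent standard variables. By \eqref{Yk}, this bound has expectation at most $C\ell2^{-\ell}$. So we may ignore these modes too.

\emph{Low modes.} Let $\nu$ be the joint law of $(\X^\inn,\alpha_0,\dots,\alpha_\ell)$ and $(\X^\out,\beta_0,\dots,\beta_\ell)$, minus the product of their laws. For $t,t'\in\C^\ell$ and $q,q'\in\Z$, integrate
\[
\exp\Big(iq\alpha_0+iq'\beta_0+i\sum_{k=1}^\ell\Im(t_k\alpha_k+t'_k\beta_k)\Big)
\]
against $\nu$ in the variables $\alpha,\beta$. The result $\hat\nu$ is a complex measure in $(\X^\inn,\X^\out)$. It vanishes unless $q'=-q$, because $\alpha_0$ is uniform.

Assume $q'=-q$. The part of the exponential that depends on $\X$ is $\prod_{z\in\X}s_-s_0s_+(z)$, with
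\[
H_-(z)=-\sum_{k=1}^\ell\frac{t_k}{\sqrt k}\Big(\frac{r_0}z\Big)^k,\qquad H_+(z)=-\sum_{k=1}^\ell\frac{t'_k}{\sqrt k}\Big(\frac z{r_3}\Big)^k.
\]
For these functions, $|H_-|\le|t|$, $|H_+|\le|t'|$ and $\I=-\sum_kt_kt'_k\lambda^k$. By \eqref{cross}, the Gaussian part has expectation
\[
\exp\Big(-\frac{Vq^2}2-\frac{|t|^2+|t'|^2}4-\frac12\Re\sum_kt_kt'_k\lambda^k\Big).
\]
The last term in the exponent is exactly $\Re\I/2$. Hence
\[
\hat\nu=e^{-Vq^2/2-(|t|^2+|t'|^2)/4}\Big(e^{\Re\I/2}D[s_-s_0s_+]-\one_{q=0}D^\inn[s_-]\otimes D^\out[s_+]\Big).
\]
If $|t|,|t'|\le m/10$ and $|q|\le m$, we apply Proposition \ref{prop:factor}. Otherwise we use the trivial bound $\|\hat\nu\|_\TV\le2e^{-(q^2+|t|^2+|t'|^2)/5}$. In both cases,
\[
\|\hat\nu\|_\TV\le Ce^{-\ell^2/2}\,e^{-(q^2+|t|^2+|t'|^2)/10}.
\]

By Fourier inversion, $\nu$ has a measure-valued density in $(\alpha,\beta)$ whose norm is at most $C^\ell e^{-\ell^2/2}$. The set where $|\alpha_k|,|\beta_k|\le e^{\ell/20}$ for all $1\le k\le\ell$ has volume at most $C^\ell e^{\ell^2/5}$. Its $|\nu|$-measure is therefore at most $C^\ell e^{-3\ell^2/10}$. By \eqref{Yk} and Chebyshev's inequality, its complement has $|\nu|$-measure at most $C\ell^3e^{-\ell/10}$.
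\end{proof}

Take $\ell=\lceil Cr\rceil$. By Claim \ref{claim:TV}, we can couple $(Z^\inn,Z^\out)$ with a pair having independent components and the same marginals, so that the pairs agree with probability at least $1-Ce^{-cr}$. Extend the two components independently to full copies of $(\X,J)$. By Claim \ref{claim:functions}, $(\X,J)$ decouples exactly at rate $Ce^{-cr}$. Proposition \ref{prop:routing} now proves Theorem \ref{theo:main} for the Ginibre ensemble. \qed

\section{The Gaussian zeros}\label{sec:GEF}
Let $f=\sum_k\zeta_ke_k$, with independent standard complex Gaussian coefficients, and let $\X$ be its zero set. The function $f^*:=e^{-\pi|z|^2/2}f$ is the projection of a complex white noise $\mathcal W$:
\[
f^*(z)=\int K(z,w)\,d\mathcal W(w),\qquad K(z,w):=e^{\pi z\bar w-\pi|z|^2/2-\pi|w|^2/2},\qquad|K(z,w)|=e^{-\pi|z-w|^2/2}.
\]

\subsubsection*{The flow}
The maps $\tau_xg(z):=e^{i\pi\Im(z\bar x)}g(z-x)$ preserve the law of $f^*$. Since $\La$ has covolume $1$, the two maps associated with its basis vectors commute. They generate an action $(S_x)_{x\in\La}$ of $\La$, with $S_x=\pm\tau_x$. Let $f_v:=e^{\pi|z|^2/2}S_{-v}f^*$. This is an entire function with the law of $f$, and its zero set is $\X-v$.

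Let $u_v\in[0,2\pi)$ be the argument of $f_v(0)=\pm f^*(v)$. For $e=(v,v')$, let $W_e$ be the increment of $\arg f_v$ along $[0,v'-v]$. This is the increment of $\arg f$ along $e$, minus $\pi\Im(v'\bar v)$. The argument principle gives the first condition in \eqref{phase}. The second holds because $f_v(v'-v)$ is a positive multiple of $f_{v'}(0)$. We define $J$ by \eqref{defJ}. The pair $(\X,J)$ is invariant.

\subsubsection*{Exponential moments}
Let $M_v$ be the maximum of $|f_v|$ on a fixed disc $\B_{C_0}$, with $C_0$ large. We use Backlund's argument. The quantity $|W_e|/\pi$ is at most one plus the number of zeros of $\Re(f_v/f_v(0))$ on $[0,v'-v]$. This real part extends from the segment to an entire function, so Jensen's formula gives
\[
|W_e|\le C\big(1+\log(M_v/|f^*(v)|)\big).
\]
By Cauchy--Schwarz, \eqref{EMW} follows if $\E\prod_{v\in S}M_v^a$ and $\E\prod_{v\in S}|f^*(v)|^{-a}$ are at most $C^{|S|}$ for some $a>0$.

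For the first product, $M_v^2\le C\int_{|z-v|\le C_0+1}|f^*|^2$. The covariance operator of $f^*$ is a projection, so $\E\exp(\frac12\int_A|f^*|^2)\le e^{|A|}$ for every bounded Borel set $A$. Since $M_v^a\le e^{aM_v^2}$, the bound follows.

For the second product, H\"older's inequality reduces us to a set $S$ in a coset of a sparse sublattice, on which the covariance matrix of $f^*$ is at least $\frac12$. On such a set, $f^*$ is the sum of i.i.d.\ complex Gaussian variables $g_v$ of variance $\frac12$ and of an independent field. We conclude using $\sup_{b\in\C}\E|g_v+b|^{-1}<\infty$.

\subsubsection*{Decoupling}
Let $f'$ be obtained by resampling $\mathcal W$ outside $\B_{2r}$, and $f''$ by resampling it inside $\B_{2r}$, independently. Then $f'$ and $f''$ are independent copies of $f$. Let $\tilde f=f'$ if $|x|\le r$, and $\tilde f=f''$ if $|x|\ge4r$. Put $s=\max(r,|x|)$. On a fixed disc, the entire function $f_x-\tilde f_x$ has variance at most $Ce^{-cs^2}$. Let $\eta=e^{-c's^2}$, with $c'$ small. By Cauchy's estimates and Markov's inequality, the $C^1$ norm of $f_x-\tilde f_x$ on $\overline\DD$ is at most $\eta^2$, except with probability $C\eta$.

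We claim that, except with probability $C\eta^{1/8}$,
\begin{equation}\label{nondeg}
|f_x|+|\partial f_x|\ge\eta\text{ on }\overline\DD,\qquad|f_x|\ge\eta\text{ on }\partial\DD,\qquad|\Im f^*|\ge\eta\text{ at the corners of }Q_x.
\end{equation}
The last condition is immediate. For the others, we may assume that the first two derivatives of $f_x$ are at most $\eta^{-1/8}$ on $\overline\DD$. A violation then implies a violation, up to a constant factor, at a point of an $\eta^{9/8}$-net. The Gaussian vector $(f_x,\partial f_x)$ is nondegenerate in $\C^2$, so the union bounds are $C\eta^{4-9/4}$ and $C\eta^{2-9/8}$.

Assume these events, and interpolate linearly from $f$ to $\tilde f$. By \eqref{nondeg}, the zeros in $Q_x$ stay simple, do not reach the boundary, and move at speed at most $2\eta$. The numbers $u_v$ and $W_e$ on $\partial Q_x$ vary continuously, so the integers $J_e$ are constant. Summing over $x$, we find that $(\X,J)$ decouples at rate $Ce^{-cr^2}$. Proposition \ref{prop:routing} completes the proof of Theorem \ref{theo:main}. \qed

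\medskip
The same estimate shows that $\X$ is local, with $\xi_x$ the restriction of $\mathcal W$ to $Q_x$, moved to $Q_0$ by $S_{-x}$.

\section{Local processes}\label{sec:local}
We now prove Theorem \ref{theo:local}. The implication $2\Rightarrow1$ is trivial.

\subsection{Short-range perturbations are of class I}
Let $p$ be short-range. Since $\E|p_0|^d<\infty$, the process $\PL$ is locally square integrable \cite[Thm.~1]{DFHL}. Its spectral measure $S$ is therefore translation bounded.

Let $\phi$ be a Schwartz function with $\hat\phi$ supported in a small ball. By Poisson's formula, $\E[\PL(\phi)\mid U]$ is constant. Averaging the conditional variance over $U$ and using Plancherel's theorem, we see that near the origin $S$ has the density
\[
s(k)=\sum_{x\in\La}e^{ik\cdot x}\,\Cov\big(e^{ik\cdot p_x},e^{ik\cdot p_0}\big).
\]
Each term is at most $C|k|^2$. By Definition \ref{def:SR}, it is also at most a negligible function of $|x|$. Hence $s(k)\le C|k|^{3/2}$, and $\int|k|^{-d-1}dS<\infty$. Since $|\widehat{\one_{\B_r}}(k)|^2\le Cr^{d-1}|k|^{-d-1}$, the number variance is $O(r^{d-1})$. This proves $3\Rightarrow2$.

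\subsection{Hyperuniformity is a conservation law}
An integer-valued variable $F(\xi)$ is \emph{local} if $\P[|F|>r]$ and $\P[F(\xi)\ne F(\xi^r)]$ are negligible. It then agrees, outside an event of negligible probability, with a function $F_r$ of the variables in $\B_r$. A field $(N_x)$ of translates of a local variable is \emph{conserved} if
\[
\sum_x\big(N_x(\xi)-N_x(\tilde\xi)\big)=0\quad\text{a.s.},
\]
where $\tilde\xi$ is obtained by resampling $\xi_0$. The sum has finitely many non-zero terms by the Borel--Cantelli lemma.

\begin{lemma}\label{lem:conserved}
If $\X$ is local and $\X+U$ is hyperuniform, then $(N_x)$ is conserved.
\end{lemma}
\begin{proof}
For finite $A\subset\La$, let $\Pi_A$ be the Hoeffding projection onto the functions of $(\xi_x)_{x\in A}$ that have mean zero in each of these variables. These projections are mutually orthogonal.

Let $\phi_R(z):=\P[z+U\in\B_R]$. This function is $C$-Lipschitz and equals $1$ on $\B_{R-C}$. Conditioning on $\X$ shows that $\Var\,\X(\phi_R)=o(R^d)$. Fix $A\ne\emptyset$. By locality, $\|\Pi_{A+y}\X(\phi_R\one_{Q_x})\|_2$ is a negligible function of $|x-y|$, uniformly in $R$. Hence
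\[
\Var\,\X(\phi_R)\ge\sum_{|y|\le R/2}\|\Pi_{A+y}\X(\phi_R)\|_2^2\ge cR^d\Big(\Big\|\sum_x\Pi_AN_x\Big\|_2^2-o(1)\Big).
\]
So $\sum_x\Pi_AN_x=0$ for all $A\ne\emptyset$. Let $\E_0$ denote integration over $\xi_0$. The series $\sum_x(N_x-\E_0N_x)$ converges in $L^2$, and all its Hoeffding components vanish. It is therefore zero, which proves the lemma.
\end{proof}

\subsection{A Poincar\'e lemma for local integer chains}
Consider the cubical complex with vertex set $\La$. A \emph{local $j$-chain} is a random integer $j$-chain, possibly of infinite support, which commutes with shifts and has local coefficients. It is specified by $\binom dj$ local variables, its coefficients at the origin. A \emph{constant} is a deterministic shift-invariant chain. Constants are cycles. A constant that is the boundary of a local chain $Y$ is zero, since it equals $\partial\,\E Y$.

\begin{proposition}\label{prop:poincare}
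Every local $j$-cycle with $j\ge1$, and every conserved local $0$-chain, is the sum of a constant and of the boundary of a local $(j+1)$-chain.
\end{proposition}

We first compare two independent copies.

\begin{lemma}\label{lem:copies}
If $Z$ is as in Proposition \ref{prop:poincare} and $\xi'$ is an independent copy of $\xi$, then $Z(\xi')-Z(\xi)=\partial Y$ for a local chain $Y=Y(\xi,\xi')$.
\end{lemma}
\begin{proof}
Order $\La$ lexicographically. Let $\xi^{[y]}$ be equal to $\xi'$ at the sites $x\le y$ and to $\xi$ elsewhere. Define $\xi^{[y-]}$ in the same way with $x<y$, and set $D_y:=Z(\xi^{[y]})-Z(\xi^{[y-]})$.

The two configurations differ by resampling the site $y$. So $D_y$ is supported in $\Lambda(y,r)$ except with negligible probability. It is a finite cycle, with total mass zero if $j=0$. Moreover $\sum_yD_y=Z(\xi')-Z(\xi)$. Indeed, this identity is a telescoping sum for the approximations $F_r$ of each coefficient, and it passes to the limit in probability.

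Such a cycle, if supported in $\Lambda(y,n)$, bounds an integer chain in the same cube whose $\ell^1$ norm is at most $Cn$ times its own. To see this, contract the cube one coordinate at a time. (For $j=d$ the cycle is zero.) Let $Y_y$ be this filling of $D_y$, in the smallest possible cube centered at $y$, and let $Y:=\sum_yY_y$.

Resample $(\xi,\xi')$ outside $\Lambda(0,3r)$. Except with negligible probability, the following holds both before and after resampling. For $\|y\|>r$, the chain $D_y$ is supported in $\Lambda(y,\|y\|/2)$, so $Y_y$ does not reach the origin. For $\|y\|\le r$, it is supported in $\Lambda(y,r)$, has coefficients at most $r$, and is not changed by the resampling. So $Y$ is well defined and local.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poincare}]
Let $C_j^n$ be the group of local $j$-chains that are functions of $n+1$ independent copies $\xi^{(0)},\dots,\xi^{(n)}$. These copies form a single i.i.d.\ field with a larger state space. Define $\delta:C_j^n\to C_j^{n+1}$ by
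\[
\delta Z:=\sum_{i=0}^{n+1}(-1)^iZ\big(\xi^{(0)},\dots,\widehat{\xi^{(i)}},\dots,\xi^{(n+1)}\big),
\]
where the hat marks an omitted argument. Then $\delta^2=0$, $\delta\partial=\partial\delta$, and $\delta$ maps constants to constants. We will use the following fact.
\begin{itemize}
\item[(E)] If $Z\in C_j^n$ and $\delta Z$ is a constant, then $Z$ is a constant when $n=0$, and $Z=\delta M+\text{constant}$ for some $M\in C_j^{n-1}$ when $n\ge1$.
\end{itemize}
The case $n=0$ is clear. For $n\ge1$, let each coefficient of $M$ at the origin be that of $Z$, with its first argument frozen at a fixed configuration $\xi^*$. Extend $M$ by shifts. At the origin, $Z-\delta M=\delta Z(\xi^*,\cdot)$, which is constant for almost every $\xi^*$. For almost every $\xi^*$, the coefficients of $M$ are also local. This follows from Fubini's theorem and Markov's inequality, after decreasing the exponent $\gamma$.

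Let $(\mathrm A_j)$ be the statement of the proposition in degree $j$, for all state spaces. For $j\ge1$, let $(\mathrm B_j)$ be the following statement:
\[
Y\in C_j^n,\ \ n\ge1,\ \ \partial\delta Y=0\quad\Longrightarrow\quad Y=\delta M+\partial V+\text{constant},\ \text{ with }M\in C_j^{n-1},\ V\in C_{j+1}^n.
\]
Both are trivial for $j=d+1$. We argue by downward induction on $j$.

\emph{$(\mathrm B_{j+1})$ implies $(\mathrm A_j)$.} By Lemma \ref{lem:copies}, $\delta Z=\partial Y$ with $Y\in C_{j+1}^1$. Then $\partial\delta Y=\delta^2Z=0$, so $Y=\delta M+\partial V+\text{constant}$. Taking boundaries gives $\delta(Z-\partial M)=0$. By (E), $Z-\partial M$ is a constant.

\emph{$(\mathrm A_j)$ and $(\mathrm B_{j+1})$ imply $(\mathrm B_j)$.} The chain $\delta Y$ is a cycle, so $\delta Y=Z_0+\partial Y'$ with $Z_0$ a constant. Then $\partial\delta Y'=-\delta Z_0$ is both a constant and a boundary, hence zero. Thus $Y'=\delta V+\partial V'+\text{constant}$, and $\delta(Y-\partial V)=Z_0$. We conclude by (E).
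\end{proof}

\subsection{Conclusion}
Assume that $\X+U$ is hyperuniform. By Lemma \ref{lem:conserved} and Proposition \ref{prop:poincare}, $(N_x)$ is a constant plus the boundary of a local $1$-chain $J$. Taking expectations shows that the constant is $1$. So $J$ is a flow for $\X$, and $\P[T_0>r]$ is negligible.

Resample $\xi$ outside $\B_{2r}$ and, independently, inside $\B_{2r}$. This gives two independent copies of $(\X,J)$. By locality and a union bound, $(\X,J)$ agrees with the first copy in the cells with $|x|\le r$, and with the second in the cells with $|x|\ge4r$, in the sense of Section \ref{sec:flows} and with negligible errors. So $(\X,J)$ decouples at a negligible rate. The first case of Proposition \ref{prop:routing} gives a short-range perturbation field. This proves $1\Rightarrow3$, and Theorem \ref{theo:local}. \qed

\end{document}
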